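\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem*{thmmain}{Theorem}
\newtheorem*{lemSZ}{Lemma 2.4}
\newtheorem*{lemexp}{Lemma 3.2}
\newtheorem*{lembez}{Lemma 3.4}
\newtheorem*{lemheavy}{Lemma 3.5}
\newtheorem*{propzero}{Proposition 3.6}
\newtheorem*{lemint}{Lemma 4.2}
\newtheorem*{propcoin}{Proposition 4.4}
\newtheorem*{propflow}{Proposition 5.2}
\newtheorem*{lemtrace}{Lemma 6.2}
\newtheorem*{lemproj}{Lemma 6.3}
\newtheorem*{propnorm}{Proposition 6.4}
\newtheorem*{thmall}{Theorem 7.1}
\newtheorem*{thmlarge}{Theorem 7.2}
\newtheorem*{thmthin}{Theorem 7.3}
\newtheorem*{correl}{Corollary 7.4}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\def\ge{\geqslant}
\def\le{\leqslant}
\newcommand{\bG}{\mathbf G}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\E}{\mathbb E}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
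\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}

\begin{document}

\title[Density of exceptional eigenvalues]
{Density of exceptional eigenvalues in random Cayley graphs of
Chevalley groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Sarnak--Xue density bound for the Cayley graph of a
finite Chevalley group of fixed type on a large fixed number of
random generators. For $\SL_2$ this answers a question of Golubev
and Kamber in all large degrees. In every degree we obtain the same
bound in a neighbourhood of the Ramanujan threshold.
\end{abstract}
\maketitle

\section{Introduction}

Let $\bG$ be a simply connected Chevalley group with irreducible
root system, for instance $\SL_2$, and let $D$ be its dimension. For
a prime power $q$ put $G=\bG(\Fq)$ and $N=|G|$. Fix $k\ge2$ and put
$r=2k-1$. A tuple $x=(x_1,\dots,x_k)\in G^k$ defines a $2k$-regular
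Cayley graph, whose adjacency operator is right multiplication by
$$A_x=\sum_{i=1}^k(x_i+x_i^{-1}).$$
We choose $x$ uniformly at random and let $q$ tend to infinity.

The spectrum of the $2k$-regular tree is $[-2\sqrt r,2\sqrt r]$, and
eigenvalues of $A_x$ outside this interval are called
{\it exceptional}. For $2<p\le\infty$ let $M_x(p)$ be the number of
eigenvalues $\lambda$ of $A_x$, counted with multiplicity, such that
$$|\lambda|\ge r^{1/p}+r^{1-1/p}.$$
A family of such graphs has the {\it Sarnak--Xue density property}
if $M_x(p)\ll_\epsilon N^{2/p+\epsilon}$ for all $p>2$ and
$\epsilon>0$. The property is modelled on the multiplicity
conjecture of \cite{SX}, and it can replace the Ramanujan property
in questions about distances and mixing (see \cite{GK} and
\cite{BL}). It is equivalent to saying that the generators satisfy at
most $N^{1+o(1)}$ reduced relations of length
$2\lfloor\log_rN\rfloor$ (see \cite{GK}).

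Random Cayley graphs of $G$ are expanders, by the work of Bourgain
and Gamburd \cite{BG} for $\SL_2$ over prime fields and of
Breuillard, Green, Guralnick and Tao \cite{BGGT2} in general. In
\cite{RS}, Rivin and Sardari conjectured that they are almost
Ramanujan, and proved a power saving for the number of exceptional
eigenvalues in each irreducible representation of $\SL_2$ over a
prime field. For the same groups, Golubev and Kamber \cite{GK} used
the method of \cite{GHSSV} to prove
$$M_x(p)\ll_\epsilon N^{1-\beta(1-2/p)+\epsilon}$$
with $\beta=1/3$. They asked whether one may take $\beta=1$, which is
the density property. We show that one may, in every type, as soon as
the degree is large.

\begin{thmmain}
There is an integer $k_0$, depending only on $D$, with the following
property. For each fixed $k\ge k_0$, with probability tending to $1$
as $q\to\infty$,
$$M_x(p)\le(\log N)^{4D+5}\,N^{2/p}\qquad\text{for all }p>2.$$
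\end{thmmain}

For $2\le k<k_0$ we prove the same inequality only in a range
$2<p\le p_0$, where $p_0>2$ depends on $D$ (Theorem 7.1). For these
degrees the question remains open when $p>p_0$. In the range
$2<p\le p_0$ the inequality also holds for the reductions, modulo
almost all primes, of a basis of any nonabelian free subgroup of
finite rank in $\SL_2(\mathbb Z)$ (Theorem 7.3).

The proof starts from a zero estimate. Reduced words of length $n$ in
generic elements cannot concentrate on a hypersurface of degree much
below $r^{n/D}$ (Section 3). This is in the spirit of the zero
estimates on commutative groups in \cite{MW} and \cite{Ph}, and of
the escape from subvarieties in \cite{EMO} and \cite{BB}; here it is
essential to have the exact exponent $1/D$. An interpolation
determinant, used as in \cite{BP} and \cite{HB}, then shows that few
words of length below $\log_rN$ share their value in $G$ (Section 4).
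In Section 5 we turn this into a count of eigenvalues by stopping each
word at its first coincidence. This settles the range $p\le p_0$. In
Section 6 we show, with the help of an inversion argument of Pisier
\cite{Pi}, that for large $k$ only the trivial eigenvalue lies beyond
that range.

\section{Chevalley groups and words}

\subsection*{2.1}
We regard $\bG$ as a closed subgroup scheme of some $\SL_d$ over
$\mathbb Z$. A polynomial on $\bG$ means a polynomial in the matrix
entries. Unless otherwise stated, the constants implied by $\ll$ and
$O$ depend only on $\bG\subset\SL_d$ and $k$. In particular they do
not depend on the field.

We recall some facts from \cite{St}. We have $q^D\ll N\le q^D$. For
large $q$ the group $G$ is perfect and the order of its centre divides
an integer $c$ depending only on $\bG$. If $l$ is the rank, the big
cell $\Omega\subset\bG$ is isomorphic over $\mathbb Z$ to
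$\mathbb A^{D-l}\times\mathbb G_m^l$, and it is dense over every
field.

\subsection*{2.2}
Let $F$ be the free group of rank $k$. The generators and their
inverses are called letters. Let $S_n$ be the set of reduced words of
length $n$, so that $|S_n|=(r+1)r^{n-1}\le2r^n$ for $n\ge1$. The value
of $w\in F$ at a tuple $x$ is written $w(x)$.

In the group algebra of $F$, the sum of the elements of $S_n$ is a
polynomial $Q_n$ in the sum of the letters. Here $Q_0=1$, $Q_1=X$,
$Q_2=X^2-r-1$ and $Q_{n+1}=XQ_n-rQ_{n-1}$ for $n\ge2$. For $n\ge1$ it
follows that
$$Q_n(z+r/z)=z^n+(r/z)^n+(1-1/r)\sum_{i=1}^{n-1}z^{n-i}(r/z)^i.$$
Hence, for all $n\ge0$,
\begin{equation}\label{Qn}
|Q_n(z+r/z)|\le(n+1)|z|^n\qquad(z\in\mathbb C,\ |z|\ge\sqrt r).
\end{equation}
By Kesten's theorem \cite{K}, the sum of the letters has norm
$2\sqrt r$ on $\ell^2(F)$.

\subsection*{2.3}
Let $K$ be an algebraically closed field. A subgroup of $\bG(K)$ is
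{\it strongly dense} if any two of its elements which do not commute
generate a Zariski dense subgroup. If $K$ is uncountable, then
$\bG(K)$ contains a strongly dense free subgroup of rank $2$, and hence
one of rank $k$. This is \cite[Theorem 1.1]{BGGT1}, the case of
$\mathrm{Sp}_4$ in characteristic $3$ being supplied in \cite{BGGT2}.

\begin{lemSZ}
Suppose that $K\supset\Fq$. Let $\Delta$ be a polynomial over $\Fq$, of
degree at most $e$, in the entries of $k$ matrices, and assume that
$\Delta$ is not identically zero on $\bG(K)^k$. Let $\mu(x)$ be the
order of vanishing of $\Delta$ at $x$. Then the mean of $\mu$ over
$G^k$ is $O(e/q)$.
\end{lemSZ}

Proof. Restrict $\Delta$ to $\Omega^k$ and multiply by a monomial in
the torus coordinates. This gives a nonzero polynomial $P$ in $kD$
variables, of degree $O(e)$, which vanishes to order at least $\mu(x)$
at each $x\in\Omega(\Fq)^k$. By the Schwartz--Zippel lemma with
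multiplicities \cite{DKSS}, the orders of vanishing of $P$ at the
points of $\Fq^{kD}$ add up to at most $q^{kD-1}\deg P$. The
complement of $\Omega(\Fq)^k$ has proportion $O(1/q)$ in $G^k$, and
there we use $\mu(x)\le e$. \qed

\section{A zero estimate}

\subsection*{3.1}
In this section $K$ is algebraically closed and $F$ is identified with
a strongly dense subgroup of $\bG(K)$. By a subvariety we mean a
nonempty irreducible closed subset of $\bG(K)$. Its degree is taken in
the affine space of matrices, and is unchanged by left translation. We
have $\deg\bG\ll1$. If a polynomial of degree at most $e$ is not
identically zero on a subvariety $U$, then by the theorems of Krull and
B\'ezout the components of its zero set in $U$ have dimension
$\dim U-1$ and total degree at most $e\deg U$. For a finite set $\cU$
of subvarieties, $\deg\cU$ is the sum of their degrees.

\begin{lemexp}
Let $\cU$ and $\cV$ be finite sets of proper subvarieties and let
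$t\ge0$. Then
$$\sum_{U\in\cU}\deg U\cdot\#\{h\in S_t\mid hU\in\cV\}
\le(t+1)\,r^{t/2}\,(\deg\cU\cdot\deg\cV)^{1/2}.$$
\end{lemexp}

Proof. The stabilizer of a proper subvariety under left translation is
a proper closed subgroup of $\bG(K)$. Its intersection with $F$ is
therefore abelian, hence cyclic. So the representation of $F$ on the
square summable functions on the set of proper subvarieties is a direct
sum of representations $\ell^2(F/C)$ with $C$ amenable. It is thus
weakly contained in $\ell^2(F)$. By 2.2, the sum of the elements of
$S_t$ acts on it with norm at most $(t+1)r^{t/2}$. Apply this to the
restrictions of the function $\sqrt{\deg}$ to $\cU$ and to $\cV$. \qed

\subsection*{3.3}
Fix integers $n,e\ge1$ and a number $0<\delta\le1$. Let $f$ be a
polynomial of degree at most $e$ whose zero set $H$ in $\bG(K)$ is not
all of $\bG(K)$. The {\it weight} of a subvariety $W$ is
$\wt(W)=e^{\dim W}\deg W$, and the weight of a set of subvarieties is
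the sum of their weights.

A {\it level} is a pair $(t,a)$, where $0\le t\le n$ and $a$ is a
letter. Let $S_t^a$ be the set of the $r^t$ words in $S_t$ which do not
end in $a^{-1}$, and put
$$\phi_{t,a}(W)=r^{-t}\,\#\{g\in S_t^a\mid gW\subset H\}.$$
For $t\ge1$, sorting $g$ by its last letter gives
\begin{equation}\label{mart}
\phi_{t,a}(W)=\frac1r\sum_{b\ne a^{-1}}\phi_{t-1,b}(bW).
\end{equation}

Put $\delta_j=4^{-j}\delta$. A subvariety $W$ of dimension $j$ is
{\it heavy} at the level $(t,a)$ if $\phi_{t,a}(W)\ge\delta_j$. It is
{\it isolated} at this level if $\phi_{t,a}(W)\ge\delta_j/2$ and $W$ is
not strictly contained in a heavy subvariety. Heavy and isolated
subvarieties are proper. Every heavy subvariety lies in a maximal one,
and maximal heavy subvarieties are isolated.

\begin{lembez}
Fix a level, an integer $j$ and a subvariety $V$. The isolated
subvarieties of dimension $j$ contained in $V$ have total weight
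$O(\delta^{-D}\wt(V))$. In particular they are finite in number.
\end{lembez}

Proof. Let the level be $(t,a)$. We may assume $m=\dim V-j\ge0$. Choose
$g_1,\dots,g_m$ independently and uniformly in $S_t^a$. Put
$\cT_0=\{V\}$. Let $\cT_i$ consist of the components of the sets
$U\cap g_i^{-1}H$, where $U$ runs over the members of $\cT_{i-1}$ with
$g_iU\not\subset H$. By 3.1 the members of $\cT_i$ have dimension
$\dim V-i$, and $\wt(\cT_i)\le\wt(V)$.

Let $W\subset V$ be isolated of dimension $j$. Suppose that
$g_1,\dots,g_{i-1}$ have been chosen, with $i\le m$, and that
$W\subset U\in\cT_{i-1}$. As $\dim U>j$, the subvariety $U$ is not
heavy, so $\phi_{t,a}(U)<\delta_j/4$. Hence with probability at least
$\delta_j/4$ we have both $g_iW\subset H$ and $g_iU\not\subset H$, and
then $W$ lies in a member of $\cT_i$. Thus $W\in\cT_m$ with probability
at least $(\delta_j/4)^m\gg\delta^D$. The lemma follows on taking the
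expectation of $\wt(\cT_m)$. \qed

\begin{lemheavy}
Put $R=n^4\delta^{-D-2}$ and let $0\le j\le D-1$. At any level $(t,a)$,
the maximal heavy subvarieties of dimension $j$ have total weight
$O(R^{D-j}e^Dr^{-t})$.
\end{lemheavy}

Proof. We use descending induction on $j$. Let $\cU$ be the set in
question, which is finite by Lemma 3.4. Let $\cV_t$ be the set of
subvarieties of dimension $j$ which are isolated at some level $(0,b)$.
For $0\le i<t$, let $\cV_i$ be the set of subvarieties $V$ of dimension
$j$ such that, for some letters $b$ and $b'$,

(1) $V$ is isolated at the level $(t-i,b)$, and

(2) $b'V$ is strictly contained in a subvariety which is heavy at the
level $(t-i-1,b')$.

We claim that
\begin{equation}\label{Vi}
\wt(\cV_i)\ll\delta^{-D}R^{D-j-1}e^Dr^{-(t-i)}\qquad(0\le i\le t).
\end{equation}
For $i=t$ this is Lemma 3.4 applied to the whole group. For $i<t$ the
set $\cV_i$ is empty if $j=D-1$. Otherwise each of its members lies in
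some $b'^{-1}V'$, where $V'$ is maximal heavy at the level $(t-i-1,b')$
and has dimension greater than $j$. So \eqref{Vi} follows from Lemma
3.4, applied to each $b'^{-1}V'$, and the induction hypothesis.

Let $U\in\cU$, choose $b_t\cdots b_1$ uniformly in $S_t^a$, and put
$b_0=a$ and $U_i=b_i\cdots b_1U$. By \eqref{mart}, the numbers
$\phi_{t-i,b_i}(U_i)$, $0\le i\le t$, form a martingale with values in
$[0,1]$ and initial value at least $\delta_j$. Stopping it when it first
falls below $\delta_j/2$, we see that with probability at least
$\delta_j/2$ it never does so. In that event let $i$ be the largest
index such that $U_i$ is isolated at the level $(t-i,b_i)$; there is
one, since $U_0$ is isolated. If $i<t$, then $U_{i+1}$ must be strictly
contained in a heavy subvariety at the level $(t-i-1,b_{i+1})$. In all
cases $U_i\in\cV_i$. Therefore
$$\delta_j/2\le\sum_{i=0}^tr^{-i}\,\#\{h\in S_i\mid hU\in\cV_i\}.$$
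Multiply by $\deg U$, sum over $\cU$ and apply Lemma 3.2. We get
$$\tfrac12\delta_j\deg\cU\le\sum_{i=0}^t(i+1)\,r^{-i/2}
(\deg\cU\cdot\deg\cV_i)^{1/2}.$$
All these subvarieties have dimension $j$, so
$\wt(\cU)\ll\delta^{-2}n^4\max_ir^{-i}\wt(\cV_i)$. Together with
\eqref{Vi} this is the assertion. \qed

\begin{propzero}
Let $f$ be a polynomial of degree at most $e$ which is not identically
zero on $\bG(K)$. If $f$ vanishes at $\delta|S_n|$ or more elements of
$S_n$, where $n\ge1$ and $0<\delta\le1$, then
$$r^{n/D}\ll n^4\delta^{-D-2}\,e.$$
\end{propzero}

Proof. Clearly $e\ge1$. The mean of $\phi_{n,a}(\{1\})$ over all
letters $a$ is $|S_n\cap H|/|S_n|\ge\delta$. So the point $1$ is heavy
at some level $(n,a)$. A maximal heavy subvariety containing it has
weight at least $1$, and Lemma 3.5 gives $1\ll R^De^Dr^{-n}$. \qed

\section{Coincidences among words}

\subsection*{4.1}
We keep the assumptions of 3.1 and let $\xi\in\bG(K)^k$ be the basis of
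$F$. A finite subset of $\bG(K)$ is {\it $e$-independent} if every
$K$-valued function on it is the restriction of a polynomial of degree
at most $e$.

\begin{lemint}
Let $n\ge1$ and $0<\delta\le1$. There is a nonempty subset
$B\subset S_n$ with $|S_n-B|\le\delta|S_n|$ which is $e$-independent for
some integer
$$1\le e\ll n^{4D}\delta^{-D(D+2)}r^{n/D}.$$
\end{lemint}

Proof. Let $C\ge1$ be the constant in Proposition 3.6 and put
$R'=Cn^4\delta^{-D-2}$. Let $e_0\ge0$ be the largest integer smaller
than $r^{n/D}/R'$. Let $\mathcal P$ be the space of functions on
$\bG(K)$ given by polynomials of degree at most $e_0$. As $D$ of the
matrix entries are algebraically independent,
$$\dim\mathcal P\ge(e_0+1)^D/D!\gg r^n/R'^D.$$
By Proposition 3.6, no nonzero element of $\mathcal P$ vanishes on a
subset of $S_n$ with at least $\delta|S_n|$ elements. Such a subset
therefore contains an $e_0$-independent set with $\dim\mathcal P$
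elements. Removing these sets one at a time, we find disjoint
$e_0$-independent sets $B_1,\dots,B_T$, with $T\ll R'^D$, whose union
$B$ misses fewer than $\delta|S_n|$ elements of $S_n$.

Let $u\in B_i$ and $i'\ne i$. Choose a polynomial $L$ of degree $1$
which vanishes at $u$ and nowhere on $B_{i'}$, and a polynomial $g$ of
degree at most $e_0$ which equals $1/L$ on $B_{i'}$. Then $1-Lg$
vanishes on $B_{i'}$ and takes the value $1$ at $u$. Multiply these
polynomials, for all $i'\ne i$, by a polynomial of degree at most $e_0$
which restricts on $B_i$ to the characteristic function of $u$. This
shows that $B$ is $T(e_0+1)$-independent. Finally,
$e_0+1\le2r^{n/D}$. \qed

\subsection*{4.3}
For a $k$-tuple $x$ in any group put
$$\nu_n(x)=|S_n|-\#\{w(x)\mid w\in S_n\}.$$
We also put
$$\kappa=\frac1{D(D+1)^2}.$$

\begin{propcoin}
{\rm (1)} If $n\ge1$ and $r^n\le q^D$, the mean of $\nu_n(x)$ over
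$x\in G^k$ is
$$O\bigl(n^{4D+1}\,r^n\,(r^n/q^D)^\kappa\bigr).$$

{\rm (2)} Let $\xi\in\bG(\mathbb Z)^k$ be a basis of a strongly dense
free subgroup of $\bG(\mathbb C)$, and let $q$ be a real number with
$r^n\le q^D$. Then the same bound, with a constant depending on $\xi$,
holds for the mean of $\nu_n(\xi\bmod\ell)$ over the primes $\ell$ in
$[q,2q]$.
\end{propcoin}

Proof. In case (1), choose $K\supset\Fq$ and $\xi$ by 2.3. In case (2),
take $K=\mathbb C$. Put $\delta=(r^n/q^D)^\kappa$ and let $B$ and $e$ be
as in Lemma 4.2. Since $r^{n/D}/q=\delta^{(D+1)^2}$, we have
\begin{equation}\label{eq}
e/q\ll n^{4D}\delta.
\end{equation}
Let $s(x)=|B|-\#\{w(x)\mid w\in B\}$. Then
$\nu_n(x)\le\delta|S_n|+s(x)$. By \eqref{eq} it is enough to show that
the mean of $s$ is $O(ne|B|/q)$.

As $B$ is $e$-independent, there are monomials $m_1,\dots,m_{|B|}$ of
degree at most $e$ such that
$$\Delta(x)=\det\bigl(m_i(w(x))\bigr)_{1\le i\le|B|,\ w\in B}$$
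is nonzero at $\xi$. Writing inverses as adjugates, we regard $\Delta$
as a polynomial with integer coefficients, of degree $O(ne|B|)$, in the
entries of $x$.

Fix $x\in G^k$. In each fibre of the map $w\mapsto w(x)$ on $B$, choose
one word and subtract its column from the columns of the others. This
produces $s(x)$ columns whose entries vanish at $x$. So $\Delta$
vanishes to order at least $s(x)$ at $x$, and (1) follows from Lemma
2.4.

In case (2), the same column operations show that the nonzero integer
$\Delta(\xi)$ is divisible by $\ell^{s(\xi\bmod\ell)}$. We have
$$\log|\Delta(\xi)|\ll|B|(ne+\log|B|)\ll ne|B|.$$
Since there are $\gg q/\log q$ primes in $[q,2q]$, this gives (2). \qed

\section{Coincidences and eigenvalues}

\subsection*{5.1}
In this section $G$ may be any finite group, of order $N$, and
$x\in G^k$ is arbitrary. For $u\in\mathbb C[G]$ let $\|u\|_2$ be the
$\ell^2$-norm of the coefficients and let $\|u\|$ be the operator norm
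in the regular representation. Then $\|uv\|_2\le\|u\|_2\|v\|$, and
$N\|u\|_2^2$ is the trace of $u^*u$ in the regular representation.

\begin{propflow}
Let $p>2$ and put $\theta=1-2/p$. For every $n\ge1$,
$$\frac{M_x(p)}N\le18kn\Bigl(2r^{-\theta n}
+\sum_{t=1}^{n-1}r^{-(1+\theta)t}\,\nu_t(x)\Bigr).$$
\end{propflow}

Proof. Write $A=A_x$. Let $\Pi\in\mathbb C[G]$ be the spectral
projection of $A$ for the eigenvalues counted by $M_x(p)$, so that
$\|\Pi\|_2^2=M_x(p)/N$. Each such eigenvalue equals $z+r/z$ for a real
number $z$ with $|z|\ge r^{(1+\theta)/2}$. Let $Y$ be the function of
$A$ which takes the value $1/z$ at this eigenvalue, and the value $0$ at
the eigenvalues not counted. Then
$$AY=\Pi+rY^2,\qquad\Pi Y=Y,\qquad\|Y\|\le r^{-(1+\theta)/2}.$$

For a reduced word $w$ of length $t\ge1$, let $w^-$ be $w$ with its last
letter removed, and put
$$\psi(w)=\bigl(w(x)-w^-(x)Y\bigr)Y^t.$$
The sum of $\psi$ over the $r$ reduced extensions of $w$ by one letter
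is
$$\bigl(w(x)A-w^-(x)-rw(x)Y\bigr)Y^{t+1}=\psi(w).$$
The sum of $\psi$ over $S_1$ is $(A-(r+1)Y)Y=\Pi-Y^2$.

For $1\le t<n$ choose $E_t\subset S_t$ with $|E_t|=\nu_t(x)$ such that
$w\mapsto w(x)$ is injective on $S_t-E_t$. Put $E_0=\varnothing$ and
$E_n=S_n$. Let $\cC_t$ be the set of words in $E_t$ having no proper
prefix in $E_1\cup\dots\cup E_{t-1}$. Each word of length $n$ has
exactly one prefix in $\cC_1\cup\dots\cup\cC_n$. So the two identities
above give
\begin{equation}\label{cut}
\Pi-Y^2=\sum_{t=1}^n\sum_{w\in\cC_t}\psi(w).
\end{equation}

If $w\in\cC_t$ then $w^-\in S_{t-1}-E_{t-1}$. Hence both $w(x)$ and
$w^-(x)$ are injective functions on the words of $\cC_t$ with a given
last letter. It follows that the sums of $w(x)$ and of $w^-(x)$ over
$\cC_t$ have $\ell^2$-norm at most $(2k|E_t|)^{1/2}$. On the other hand
$\|\Pi-Y^2\|_2\ge\frac23\|\Pi\|_2$, since $\|Y\|^2\le1/r\le1/3$. Thus
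\eqref{cut} yields
$$\|\Pi\|_2\le3\sum_{t=1}^nr^{-(1+\theta)t/2}\,(2k|E_t|)^{1/2}.$$
We conclude by the Cauchy--Schwarz inequality and the bound
$|E_n|\le2r^n$. \qed

\section{The largest nontrivial eigenvalue}

\subsection*{6.1}
We return to $G=\bG(\Fq)$, with $q$ large. Fix $0<\eta<1/2$ and put
$\alpha=1/2+\eta$. Throughout this section $\pi$ is a nontrivial
irreducible unitary representation of $G$, and $\tau$ is the trace
divided by $\dim\pi$. By a theorem of Gluck (\cite{Gl1}, \cite{Gl2}),
$$|\tau(\pi(g))|\ll q^{-1/2}$$
for every such $\pi$ and every noncentral $g\in G$. The next lemma is a
moment estimate of the kind used in \cite{RS}.

\begin{lemtrace}
Let $b\ge2$ and let $y$ be uniform in $G^b$. Let $P$ be the spectral
projection of $\pi(A_y)$ for the eigenvalues of absolute value greater
than $4b^\alpha$. Then $\E P$ is a scalar of size $O(q^{-\eta})$, where
the constant depends only on $\bG$ and $b$.
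\end{lemtrace}

Proof. The law of $y$ is invariant under simultaneous conjugation, so
$\E P$ is the scalar $\E\tau(P)$ by Schur's lemma. Let $L$ be the
largest even integer with $b^L\le q$.

Let $w$ be a nontrivial reduced word of length at most $L$ in $b$
generators. By 2.3, some entry of $w^c-1$ is not identically zero on
$\bG(K)^b$, where $c$ is as in 2.1. By Lemma 2.4, $w(y)$ is central with
probability $O(L/q)$. Hence $\E|\tau(\pi(w(y)))|\ll q^{-1/2}$.

Of the $(2b)^L$ products of $L$ letters, at most $(8b)^{L/2}$ are trivial
in the free group, by Kesten's theorem. So
$$\E\tau(\pi(A_y)^L)\le(8b)^{L/2}+O\bigl((2b)^Lq^{-1/2}\bigr)
\ll(8b)^{L/2}.$$
Dividing by $(4b^\alpha)^L$, we find
$\E\tau(P)\ll b^{-\eta L}\ll q^{-\eta}$. \qed

\

The following lemma is a variant, in operator norm, of the M\"obius
inversion argument of \cite{Pi}.

\begin{lemproj}
Let $P_1,\dots,P_m$ be orthogonal projections on a Hilbert space and let
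$s\ge2$. Suppose that the sum of the products $P_{j_1}\cdots P_{j_s}$,
over all $s$-tuples of distinct indices, has norm at most $1$. Then
$\|P_1+\dots+P_m\|\le s^2$.
\end{lemproj}

Proof. Put $\Lambda=\|\sum_jP_j\|$. For a permutation $\sigma$ of
$\{1,\dots,s\}$, let $T_\sigma$ be the sum of $P_{j_1}\cdots P_{j_s}$
over the tuples which are constant on the cycles of $\sigma$. The sum
over tuples of distinct indices is
$\sum_\sigma\operatorname{sgn}(\sigma)T_\sigma$, and
$\|T_1\|=\Lambda^s$.

We claim that $\|T_\sigma\|\le\Lambda^{c(\sigma)}$, where $c(\sigma)$ is
the number of cycles. Introduce an auxiliary space $\mathbb C^m$, with
orthonormal basis $(e_j)$, for each cycle of length at least $2$. Then
$T_\sigma$ is a product of $s$ operators, one for each position, each
acting as the identity on the auxiliary spaces of the other cycles. At a
fixed point of $\sigma$ the operator is $\sum_jP_j$, of norm $\Lambda$.
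At the rightmost position of a longer cycle it is
$v\mapsto\sum_jP_jv\otimes e_j$, and at the leftmost position it is the
adjoint of this map; both have norm $\Lambda^{1/2}$. At the other
positions it is $v\otimes e_j\mapsto P_jv\otimes e_j$, of norm at most
$1$. This proves the claim.

As $\sum_\sigma\Lambda^{c(\sigma)}=\Lambda(\Lambda+1)\cdots(\Lambda+s-1)$,
we obtain
$$2\Lambda^s\le1+\Lambda(\Lambda+1)\cdots(\Lambda+s-1).$$
If $\Lambda>s^2$, the product on the right is at most
$\exp(1/2)\Lambda^s<\frac53\Lambda^s$. Then $\Lambda^s<3$, which is
absurd. \qed

\begin{propnorm}
There is a constant $C_0$, depending only on $D$ and $\eta$, such that
for each fixed $k$, with probability tending to $1$ as $q\to\infty$,
$$\|\pi(A_x)\|\le C_0k^\alpha\qquad\text{for all nontrivial }\pi.$$
\end{propnorm}

Proof. Choose integers $s\ge2$ with $\eta s>D$ and $m>2$ with
$s^2(2/m)^\alpha\le1/2$. Put $C_0=8m$. We use induction on $k$. For
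$k\le2m$ the bound $\|\pi(A_x)\|\le2k$ suffices.

Let $k>2m$. Divide the generators into $m$ blocks, whose sizes $b_j$
satisfy $2\le b_j\le2k/m$. Accordingly $\pi(A_x)=B_1+\dots+B_m$. Let
$P_j$ be the projection attached to $B_j$ in Lemma 6.2. The $P_j$ are
independent and have scalar expectations. For distinct $j_1,\dots,j_s$ we
may therefore integrate out $P_{j_1},\dots,P_{j_s}$ in turn, and we get
$$\E\operatorname{tr}\bigl((P_{j_1}\cdots P_{j_s})^*
P_{j_1}\cdots P_{j_s}\bigr)\ll q^{-\eta s}\dim\pi.$$
Since $\sum_\pi\dim\pi\le q^D$, the sum of these expectations over all
$\pi$ and all tuples tends to $0$. So, with probability tending to $1$,
all these products have norm at most $m^{-s}$. By Lemma 6.3 we then have
$\|\sum_jP_j\|\le s^2$ for all $\pi$.

Put $\Gamma=C_0(2k/m)^\alpha$. By induction, with probability tending to
$1$ we also have $\|B_j\|\le\Gamma$ for all $j$ and $\pi$. Then
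$\pm B_j\le4k^\alpha+\Gamma P_j$ as self-adjoint operators, and so
$$\|\pi(A_x)\|\le4mk^\alpha+\Gamma s^2\le C_0k^\alpha.$$
This completes the induction. \qed

\section{Proofs of the main results}

Define $p_0>2$ by $2/p_0=1-\kappa$, with $\kappa$ as in 4.3.

\begin{thmall}
Let $k\ge2$. With probability $1-O(1/\log q)$ we have, for all $p>2$,
$$M_x(p)\le(\log N)^{4D+5}\,N^{\max(2/p,\,2/p_0)}.$$
\end{thmall}

Proof. We may assume that $q$ is large. Let $n$ be the least integer with
$r^n\ge q^D$, and put
$$\Xi(x)=\sum_{t=1}^{n-1}r^{-t}\,(q^D/r^t)^\kappa\,\nu_t(x).$$
By Proposition 4.4(1), $\E\Xi\ll n^{4D+2}$. So $\Xi(x)\le n^{4D+3}$ with
probability $1-O(1/n)$. This event does not depend on $p$, and we assume
that it holds.

Let $\theta=1-2/p$ and $\theta'=\min(\theta,\kappa)$. For $t<n$ we have
$r^t<q^D$, and hence
$$r^{-\theta t}(r^t/q^D)^\kappa\le r^{-\theta't}(r^t/q^D)^{\theta'}
=q^{-D\theta'}.$$
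Also $r^{-\theta n}\le q^{-D\theta'}$. Proposition 5.2 now gives
$$M_x(p)/N\le18kn\,(2+\Xi(x))\,q^{-D\theta'}
\ll(\log N)^{4D+4}N^{-\theta'}.$$
As $1-\theta'=\max(2/p,2/p_0)$, the theorem follows. \qed

\

The theorem of the introduction is the next statement.

\begin{thmlarge}
There is $k_0=k_0(D)$ such that for each fixed $k\ge k_0$, with
probability tending to $1$ as $q\to\infty$,
$$M_x(p)\le(\log N)^{4D+5}\,N^{2/p}\qquad\text{for all }p>2.$$
\end{thmlarge}

Proof. For $p\le p_0$ this is Theorem 7.1. Apply Proposition 6.4 with
$\eta=\kappa/4$, and choose $k_0$ such that
$$C_0k^{1/2+\kappa/4}<(2k-1)^{1/2+\kappa/2}=r^{1-1/p_0}$$
for all $k\ge k_0$. The trivial representation occurs once in the regular
representation. So, with probability tending to $1$, we have $M_x(p)=1$
for all $p\ge p_0$. \qed

\begin{thmthin}
Let $k\ge2$ and let $\xi\in\bG(\mathbb Z)^k$ be a basis of a strongly
dense free subgroup of $\bG(\mathbb C)$. For a set of primes $\ell$ of
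density $1$, the inequality of Theorem 7.1 holds for
$G=\bG(\mathbb F_\ell)$, $x=\xi\bmod\ell$ and all $p>2$.
\end{thmthin}

Proof. Repeat the proof of Theorem 7.1, averaging over the primes
$\ell\in[q,2q]$ by means of Proposition 4.4(2). For these primes
$q^D\ll N\ll q^D$, and the inequality fails for at most a proportion
$O(1/\log q)$ of them. \qed

\begin{remark}
1. A proper closed subgroup of $\SL_2(\mathbb C)$ is virtually solvable.
Hence every nonabelian free subgroup of $\SL_2(\mathbb Z)$ is strongly
dense. In particular Theorem 7.3 applies to the pair
$\left(\begin{smallmatrix}1&3\\0&1\end{smallmatrix}\right)$,
$\left(\begin{smallmatrix}1&0\\3&1\end{smallmatrix}\right)$ discussed in
\cite{GK}. For $\SL_2$ we have $\kappa=1/48$ and $p_0=96/47$.

2. The integer $k_0$ can be computed from the proof, but it is large. The
size of $k$ is used only to exclude nontrivial eigenvalues of absolute
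value at least $r^{1/p_0}+r^{1-1/p_0}$. Thus Theorem 7.2 extends to any
degree for which such a spectral gap is known.
\end{remark}

\

The equivalence in \cite{GK} between density and path counting takes the
following form here.

\begin{correl}
Let $k\ge k_0$. With probability tending to $1$ as $q\to\infty$, we have
for all $n\ge1$
$$\#\{w\in S_n\mid w(x)=1\}\ll
n^2(\log N)^{4D+5}\Bigl(r^{n/2}+\frac{r^n}N\Bigr).$$
\end{correl}

Proof. The left side is the mean of $Q_n(\lambda)$ over the $N$
eigenvalues of $A_x$. Write $\lambda=z+r/z$ with $|z|=r^{(1+\theta)/2}$
and $0\le\theta\le1$. Let $0\le j<n$. By Theorem 7.2, the eigenvalues
with $j/n\le\theta\le(j+1)/n$ have proportion at most
$(\log N)^{4D+5}N^{-j/n}$. By \eqref{Qn} they contribute
$$O\bigl(n(\log N)^{4D+5}\,r^{n/2}\,(r^{n/2}/N)^{j/n}\bigr)$$
to the mean. Summing over $j$ gives the result. \qed

\end{document}
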